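\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\sa}{{\mathsf a}}
\newcommand{\z}{{\bf z}}

\begin{document}

\title[Blow-up for Ideal Magnetohydrodynamics]
{Finite Time Blow-up for Two Dimensional Incompressible Magnetohydrodynamic Flows with Zero Magnetic Diffusivity and Zero Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
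\keywords{Ideal incompressible MHD, finite time blow-up, two dimensions.}

\begin{abstract}
We prove that classical solutions of the ideal incompressible magnetohydrodynamic equations in the plane can blow up in finite time. The initial data have finite energy, belong to $C^{1,\alpha}$ for some $\alpha>0$, and are smooth away from one point. There is no force and no boundary. The maximum of the vorticity is comparable to the inverse of the remaining time. The proof rests on the frozen-in law: a weak magnetic field which is stretched and then released leaves behind a strong vorticity, and this vorticity is used to stretch and release a field at a smaller scale.
\end{abstract}

\maketitle

\section{Introduction}

A perfectly conducting fluid carries its magnetic field lines with it, and the tension of these lines in turn accelerates the fluid. For an incompressible flow in the plane this exchange is governed by
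\begin{equation}\label{e1}
\begin{cases}
\partial_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla\Pi=\mu\Delta u,\\
\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad \Dv u=\Dv B=0,
\end{cases}
\end{equation}
where $u$ is the velocity, $B$ the magnetic field, $\Pi$ the total pressure and $\mu\ge0$ the viscosity. The basic question is whether classical solutions exist for all time.

Near a nonzero constant field they do. For $\mu>0$ this was proved in \cite{LXZ,RWXZ}, and by Hu and Lin \cite{HL} in critical Besov spaces, by expressing $B$ through the deformation gradient of the flow. For $\mu=0$ and localized perturbations it goes back to \cite{BSS}. These results are perturbative, and they do not tell whether the coupling between $u$ and $B$ can produce a singularity.

We answer this question for $\mu=0$. Write $u=\nabla^\perp\phi$ and $B=\nabla^\perp\psi$, with $\nabla^\perp=(-\partial_2,\partial_1)$, and let $\omega=\Delta\phi$ and $j=\Delta\psi$ be the vorticity and the current. Then \eqref{e1} becomes
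\begin{equation}\label{e2}
\partial_t\omega+u\cdot\nabla\omega=B\cdot\nabla j,\qquad \partial_t\psi+u\cdot\nabla\psi=0 .
\end{equation}
This system is locally well posed for $(u,B)\in C^{1,\alpha}\cap L^2$; see \cite{MY} for the local theory and \cite{CKS} for a blow-up criterion. When $B=0$ it is the two dimensional Euler equation, whose $C^{1,\alpha}$ solutions are global \cite{W}. Thus any singularity must be of magnetic origin. This is in contrast with three dimensions, where Elgindi's $C^{1,\alpha}$ blow-up for the Euler equations \cite{E} already gives a singular solution with $B=0$.

The regularity problem for \eqref{e2} has been studied at least since the numerical work \cite{FPSM}, which found current sheets but no singularity in finite time. Some scenarios for the collapse of a sheet were excluded in \cite{CM}. Recent negative results for MHD systems concern norm inflation \cite{BGG,WYY} and weak solutions which blow up instantaneously \cite{D}. To our knowledge, no classical finite energy solution of \eqref{e2} was known to break down in finite time.

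The difficulty is that stretching a magnetic field produces a thin sheet, and a thin sheet induces almost no strain. Our main observation is that the vorticity created in the sheet survives when the stretching is undone. It is then no longer confined to a thin set, and it does induce a strain. We build a solution whose strain at the origin changes sign infinitely often, with growing deformations and shrinking time intervals.

Several ideas come from the study of the Euler equations. The strain produced by vorticity which is odd in both variables and spread over many scales appears in Bahouri and Chemin \cite{BC} and in the key lemma of Kiselev and \v Sver\'ak \cite{KS}. The reduction to a one dimensional model for small H\"older exponent is due to Elgindi \cite{E}; see \cite{CH,EP} for the Boussinesq system. Blow-up through an infinite chain of pieces, each deformed by the larger ones, was introduced by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. We also use the idea behind partial Schauder estimates \cite{DK}, and Gevrey norms with a decreasing radius as in \cite{KV}.

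Section 2 describes the mechanism and states the main theorem. Section 3 introduces the function spaces. Section 4 analyzes one piece of the solution, and Section 5 assembles the pieces. Two lemmas are proved in the Appendix.

\section{Main Results}

We call a function \emph{symmetric} if it is odd in $x_1$ and in $x_2$, and a vector field symmetric if it is $\nabla^\perp$ of such a function. System \eqref{e2} preserves the symmetry of $(\omega,\psi)$. In the first quadrant we use the coordinates
\[
y_i=\log x_i,\qquad \rho=\tfrac12(y_1+y_2),\qquad q=y_1-y_2,\qquad Z_i=x_i\partial_i=\partial_{y_i}.
\]

\subsection{Generation of vorticity}
If $X$ is the flow map, then $\psi(t)\circ X=\psi_0$. This is the planar form of the frozen-in law $B\circ X=(\nabla X)B_0$ used in \cite{HL}. Suppose that $X(t,a)=(e^{\Gamma/2}a_1,e^{-\Gamma/2}a_2)$ with $\Gamma=\Gamma(t)$, so that $\rho$ is conserved and $q$ is shifted by $\Gamma$. The bracket $\{f,g\}=\partial_1f\partial_2g-\partial_2f\partial_1g$ is invariant under $X$, and $B\cdot\nabla j=\{\psi,j\}$. Hence
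\begin{equation}\label{lin}
(B\cdot\nabla j)\circ X=e^{\Gamma}\{\psi_0,\partial_2^2\psi_0\}+e^{-\Gamma}\{\psi_0,\partial_1^2\psi_0\}.
\end{equation}
The first bracket can be given either sign on average.

\begin{Proposition}\label{p1}
Let $w_1=w_3=1$, $w_2=\cos3\rho$, and $\psi_i=x_1^{1/2}x_2^{3/2}w_i(\rho)$. Then $\{\psi_i,\partial_2^2\psi_i\}=W_i(\rho)$, where $W_1=W_3=-\frac34$ and $W_2$ is smooth and periodic with mean $\frac34$.
\end{Proposition}

\begin{proof}
On functions of $\rho$ both $Z_1$ and $Z_2$ act as $D=\frac12\partial_\rho$. We have $\partial_2^2\psi_i=x_1^{1/2}x_2^{-1/2}g$ with $g=(D+\frac32)(D+\frac12)w_i$. The bracket equals
\[
(D+\tfrac12)w_i\,(D-\tfrac12)g-(D+\tfrac32)w_i\,(D+\tfrac12)g=-(D+1)(w_ig).
\]
If $w_i=1$ then $g=\frac34$. If $w_i=\cos3\rho$ then $g=-\frac32\cos3\rho-3\sin3\rho$.
\end{proof}

\subsection{Main Results}

\begin{Theorem}\label{MT}
There exist $\alpha>0$, $T^*<\infty$ and divergence free fields $u_0,B_0\in C^{1,\alpha}(\R^2)\cap L^2(\R^2)$ with the following properties. The data are smooth away from the origin, and $\omega_0$ and $B_0$ have compact support. System \eqref{e1} with $\mu=0$ has a unique solution $(u,B)\in C([0,T^*);C^{1,\alpha}\cap L^2)$ with these data, and for some $c,C>0$
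\begin{equation}\label{rate}
\frac{c}{T^*-t}\le\|\omega(t)\|_{L^\infty}\le\frac{C}{T^*-t},\qquad 0\le t<T^*.
\end{equation}
Moreover, $\|j(t)\|_{L^\infty}\ge\exp\big((T^*-t)^{-c}\big)$ along a sequence of times tending to $T^*$.
\end{Theorem}

\begin{Remark}
We add a few comments.
\begin{itemize}
\item By the scaling $(u,B)\mapsto\epsilon(u,B)(\epsilon t,x)$, the data can be taken arbitrarily small. Thus the background field in \cite{BSS} cannot be omitted in the H\"older class.
\item The exponent $\alpha$ is small and has not been optimized. The theorem does not decide the case of $C^\infty$ data.
\item The fluid has to retain its vorticity at small scales, so the argument does not apply when $\mu>0$.
\end{itemize}
\end{Remark}

Here is the strategy. Let $P$ be large and let $\psi_0=\kappa x_1^{1/2}x_2^{3/2}w$, where $w$ is supported in $0.49P<q<0.95P$. Then $\nabla B_0$ has size $\kappa e^{q/2}$, which is exponentially small if $\kappa\approx e^{-P/2}$. Nevertheless, by \eqref{lin}, an external strain which reaches $\Gamma=P$ creates a vorticity proportional to $\kappa^2e^P\approx1$. When $\Gamma$ then decreases to about $-P/2$, this vorticity arrives at the diagonal $q=0$ and begins to strain the region near the origin.

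We spread $w$ over $3KP$ units of $\rho$, with $K$ large, and call the result a \emph{band}. The strain induced by a band is much larger than its vorticity, so its motion reduces to a one dimensional model. We design the band so that it drives the deformation at the origin to about $-1.1P$ and back, faster than the external strain did. After exchanging $x_1$ and $x_2$, this is the motion required by a smaller band, with $P$ replaced by about $1.1P$. The geometric growth of $P$ pays for the H\"older continuity of the data.

\section{Conormal H\"older Spaces}

For a function on the first quadrant, $\|f\|_{C^k}$ and $\|f\|_k$ denote the norms of $y\mapsto f(e^{y_1},e^{y_2})$ in $C^k(\R^2)$ and $C^{k,1/2}(\R^2)$. The spaces $L^2$, $H^2$, $C^\alpha$ and $C^{1,\alpha}$, and the symbol $\nabla$, refer to the variable $x$. For a symmetric vector field $a$ we put $v^a=(a_1/x_1,a_2/x_2)$, which is the same field written in the coordinates $y$. For a symmetric vorticity $\omega$ we define
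\begin{equation}\label{S}
\cS(r)=\frac4\pi\int_{\substack{x_1,x_2>0\\|x|>r}}\frac{x_1x_2}{|x|^4}\,\omega\,dx=\frac1\pi\iint_{|x|>r}\omega\,\sech^2q\,dq\,d\rho .
\end{equation}
If $\omega$ vanishes near the origin, then $\cS(0)=\partial_1u_1(0)$. Also $|r\cS'(r)|\le C\|\omega\|_{L^\infty}$.

\begin{Lemma}\label{BS}
Let $\omega$ be smooth, symmetric and supported in $\{|\log|x||\le N\}$, where $N\ge1$. Let $u=\nabla^\perp\Delta^{-1}\omega$ and $v=v^u$. Then
\begin{itemize}
\item[(a)] $\|\nabla_yv\|_{k-1}\le C_k\|\omega\|_k$ for $k\ge1$;
\item[(b)] $|v_1(x)-\cS(|x|)|+|v_2(x)+\cS(|x|)|\le C\|\omega\|_0$;
\item[(c)] $\|\nabla u\|_{L^\infty}\le CN\|\omega\|_0$ and $\|v\|_{C^k}\le C_kN\|\omega\|_k$;
\item[(d)] if $\omega$ is supported in $\{|x_2|\le\epsilon|x_1|\}$, then $\|v\|_{C^k}\le C_kN\epsilon^{1/3}\|\omega\|_k$.
\end{itemize}
\end{Lemma}

We shall use the standard estimate for $\partial_tf+V\cdot\nabla_yf=g$ (see \cite[Chapter 3]{BCD}): for $k\ge1$ and $t\ge t'$,
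\begin{equation}\label{tr}
\|f(t)\|_k\le C_k\|f(t')\|_k+C_k\int_{t'}^t\Big(\|g\|_k+\|\nabla_yV\|_{L^\infty}\|f\|_k+\|\nabla_yf\|_{L^\infty}\|\nabla_yV\|_{k-1}\Big).
\end{equation}

High derivatives will be measured in $L^2$. Let $\cL_i$ be the Lie derivative along $Z_i$, that is, $(\cL_ia)_l=Z_ia_l-\delta_{il}a_l$. It preserves symmetric fields, and
\[
v^{\cL_ia}=Z_iv^a,\qquad \cL_i(a\cdot\nabla b)=\cL_ia\cdot\nabla b+a\cdot\nabla\cL_ib .
\]
Put $E_k(a)=\max_{|\gamma|=k}\|\cL^\gamma a\|_{L^2}$, and let $\mathbb P$ be the Leray projection.

\begin{Lemma}\label{Lie}
Let $a,b$ be smooth symmetric vector fields.
\begin{itemize}
\item[(a)] The norm $\|a\cdot\nabla b\|_{L^2}$ is bounded by each of
\[
C\|v^a\|_{L^\infty}\big(E_0(b)+E_1(b)\big)\quad\text{and}\quad C\|v^b\|_{C^1}\big(E_0(a)+E_1(a)\big).
\]
\item[(b)] For any vector field $F$, $\cL^\gamma\mathbb PF=\sum_{\beta\le\gamma}\binom\gamma\beta\mathbb P_\beta\cL^{\gamma-\beta}F$. Here $\mathbb P_0=\mathbb P$. For $\beta\ne0$, $\mathbb P_\beta$ annihilates divergence free fields and has norm at most $C^{|\beta|}|\beta|!$ on $L^2$.
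\item[(c)] Suppose that $a=\nabla^\perp\Delta^{-1}\zeta$ with $\zeta$ supported in $\{\lambda^{-1}\le|x_1|,|x_2|\le\lambda\}$. Then $E_k(a)\le C_k\lambda^C\|\zeta\|_{C^k}$, and for $|\gamma|=l$,
\[
\|Z^\gamma v^a\|_{L^\infty}+\|Z^\gamma\zeta\|_{L^\infty}\le C\lambda^C\sum_{m\le l}C^{l-m}\frac{l!}{m!}\max_{i\le3}E_{m+i}(a).
\]
\end{itemize}
\end{Lemma}

Both lemmas are proved in the Appendix. From now on $s=1.1$. A function is called \emph{Gevrey} if its derivatives of order $k$ are bounded by $C^{k+1}k!^s$.

\section{Estimates for a Single Band}

\subsection{The model}
In the next lemma $\sigma\in[0,3]$ labels the scales of a band, from the largest to the smallest, and $\theta$ is a rescaled time. The function $Q$ is the external deformation, and $\sQ(\sigma,\theta)$ is the deformation at the scale $\sigma$.

\begin{Lemma}\label{model}
There are constants $\theta_e\in(1,2)$, $C_0\ge3$, $M\ge100C_0$, $\eta\in(0,1)$, and Gevrey functions $\sa_i(\sigma,p)$ with compact support in $(i-1,i)\times(0.49,0.95)$, $i=1,2,3$, with the following properties. The function $f=\sa_1^2-\sa_2^2+\sa_3^2$ satisfies $3\|f\|_{L^\infty}\le C_0-2$. Let $Q\in C^1[\theta_1,\theta_e]$, $\theta_1<0$, satisfy
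\[
Q(\theta_1)=0,\quad Q(0)=\tfrac12,\quad 0\le Q'\le C_0/M,\quad Q'\ge1/(2M)\ \text{on }[\theta_1,0].
\]
Suppose that on $[0,3]\times[\theta_1,\bar\theta]$, where $\bar\theta\le\theta_e$, a function $\sQ$ satisfies
\begin{equation}\label{m1}
|\sQ(\sigma,\theta_1)|\le\eta,\qquad \Big|\partial_\theta\sQ-Q'-\int_0^\sigma f\big(\sigma',\sQ(\sigma',\theta)\big)\,d\sigma'\Big|\le\eta .
\end{equation}
Then $-0.85\le\sQ\le1.15$. If $\bar\theta=\theta_e$, then $Q_c=\sQ(3,\cdot)$ satisfies
\[
Q_c\le0.6\ \text{on }[\theta_1,0],\qquad 1.08\le\max Q_c\le1.12,\qquad Q_c(\theta_e)\le-0.58,
\]
and there is $\theta_*\in[1,\theta_e)$ such that $Q_c>0$ on $[0,\theta_*]$ and $Q_c'\le-1$ on $[\theta_*,\theta_e]$.
\end{Lemma}

\begin{proof}
For a Lipschitz function $g(p)$, the problem $\partial_\theta\sQ=\int_0^\sigma g(\sQ)\,d\sigma'$ with constant initial value has a unique solution. By scaling it has the form $\Theta(\sigma\theta)$, where
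\begin{equation}\label{ode}
\xi\Theta'(\xi)=\int_0^\xi g(\Theta(\xi'))\,d\xi'.
\end{equation}
Suppose that $g\ge0$ has compact support and $g(\Theta(0))>0$. Then $\xi\Theta'$ is positive and nondecreasing. So $\Theta$ increases to $+\infty$, and $\xi\Theta'$ is eventually constant. In particular $\Theta$ travels beyond the support of $g$.

\texttt{Step 1: The two inner layers.}
Choose a smooth $f_3\ge0$ supported in $(0.85,0.95)$ with $f_3(0.9)>0$. After multiplying it by a constant, the solution $\Theta_3$ of \eqref{ode} with $g=f_3$ and $\Theta_3(0)=0.9$ satisfies $\Theta_3(1)=1.1$.

Let $\epsilon$ be small and $m_*$ large, and put $\theta_*=1+\epsilon/m_*$. Take a smooth nondecreasing $m(\xi)$, equal to $\epsilon\xi$ on $[0,1]$ and to $m_*$ on $[\theta_*,\infty)$. Put $\Theta_2(\xi)=0.9-\int_0^\xi m(\xi')\,d\xi'/\xi'$ and define $f_2(\Theta_2(\xi))=-m'(\xi)$. Since $\Theta_2(\theta_*)\ge0.9-2\epsilon$, the function $f_2$ extends to a smooth nonpositive function supported in $(0.85,0.95)$. By construction $\Theta_2$ solves \eqref{ode} with $g=f_2$.

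Let $f^0(\sigma,p)=f_i(p)$ for $\sigma\in(i-1,i)$, and solve $\partial_\theta\tilde\sQ=\int_1^\sigma f^0(\sigma',\tilde\sQ)\,d\sigma'$ for $\sigma\in[1,3]$ with initial value $0.9$. For $\sigma\le2$ we have $\tilde\sQ=\Theta_2((\sigma-1)\theta)$. For $\sigma\ge2$ and $\theta\le\theta_*$, Gronwall's inequality gives $\tilde\sQ=\Theta_3((\sigma-2)\theta)+O(\epsilon)$, with a constant depending only on $f_3$. For $\sigma\ge2$ and $\theta\ge\theta_*$ we have $|\partial_\theta\tilde\sQ+m_*/\theta|\le\|f_3\|_{L^\infty}$. Hence $\tilde\sQ(3,\cdot)$ reaches $-0.6$ at a time $\theta_e=1+O(1/m_*)$. Fix $\epsilon$ and $m_*$ so that on $[0,\theta_e]$
\begin{gather*}
-0.81\le\tilde\sQ\le1.11,\qquad \max\tilde\sQ(3,\cdot)\ge1.09,\\
\tilde\sQ(3,\cdot)\ge0.8\ \text{on }[0,\theta_*],\qquad \partial_\theta\tilde\sQ(3,\cdot)\le-2\ \text{on }[\theta_*,\theta_e].
\end{gather*}

\texttt{Step 2: The outer layer.}
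Let $g\ge0$ be smooth and supported in $(-1,1)$ with $g(0)>0$, and let $\Theta$ solve \eqref{ode} with $\Theta(0)=0$. Put $f_1(p)=\lambda g((p-\frac12)/d)$, and let $\sQ^0$ solve $\partial_\theta\sQ^0=\int_0^\sigma f^0(\sigma',\sQ^0)\,d\sigma'$ on $[0,3]$ with initial value $\frac12$. For $\sigma\le1$ we have $\sQ^0=\frac12+d\,\Theta(\lambda\sigma\theta/d)$. Given small $\theta_0$ and $d$, choose $\lambda$ so that $\sQ^0(1,\theta_0)=0.9$. Note that $0\le\partial_\theta\sQ^0(1,\theta)\le Cd/\theta$, with $C$ depending only on $g$.

For $\sigma\ge1$ and $\theta\le\theta_0$ we have $\sQ^0(\sigma,\theta)=\sQ^0(1,\theta)+O(\theta_0)$. For $\sigma\ge1$ and $\theta\ge\theta_0$, Gronwall's inequality gives
\[
|\sQ^0-\tilde\sQ|\le C\big(\theta_0+d\log(2/\theta_0)\big).
\]
The same bound holds for the $\theta$-derivatives when $\theta\ge1$. These constants do not depend on $f_1$. Taking $\theta_0$ small and then $d$ small, we find that $\sQ^0$ has all the asserted properties on $[0,\theta_e]$, with strict inequalities. Fix $f_1$ and put $C_0=3\|f^0\|_{L^\infty}+5$.

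\texttt{Step 3: Stability.}
Let $M$ be large, $\eta'\ll M^{-2}$ and $\eta\ll\eta'/M$. By approximating $|f_i|^{1/2}$, choose the $\sa_i$ so that $|f|\le\|f^0\|_{L^\infty}+1$, $f=0$ for $p\le\frac12-\eta'$, and $|f-f^0|\le\eta'$ for $p\ge\frac12-\frac12\eta'$ and all $\sigma$ outside a set of measure $\eta'$. For $\sigma>1$ the last bound then holds for every $p$.

We have $\theta_1\ge-M$, and $Q\le\frac12-2\eta'$ for $\theta\le-4M\eta'$. On that interval a continuity argument gives $|\sQ-Q|\le2M\eta$ and $f(\sigma,\sQ)=0$. Hence $|\sQ-Q|\le CM\eta'$ for $\theta\le0$. For $\sigma\le1$ we have $f\ge0$, so that $\sQ\ge Q-2M\eta\ge\frac12-\frac12\eta'$ when $\theta\ge0$. Therefore, for $\theta\ge0$,
\[
|\partial_\theta(\sQ-\sQ^0)|\le C\sup_\sigma|\sQ-\sQ^0|+C\eta'+C_0/M,
\]
where $C$ depends only on $f^0$. So $\sQ$ and $\partial_\theta\sQ$ are as close as we wish to $\sQ^0$ and $\partial_\theta\sQ^0$.
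\end{proof}

\subsection{A band in an external flow}
Let $K$ be a large constant, let $P$ be larger still, and put $\Lambda=e^P$. Let $1\le\nu\le e^{\sqrt P}$.

\begin{Definition}\label{adm}
Let $S$ be continuous on $[0,T]$, $T\le1$, and put $\Gamma(t)=2\int_0^tS$ and $Q=-\Gamma/P$. We say that $S$ is \emph{$(P,\nu)$-admissible} if there are times $0\le t_0<t_1<t_2<T$, with $T=t_2+\theta_e/\nu$ and $T-t_0\le2M/\nu$, such that
\begin{itemize}
\item[(A1)] $\min Q=-1$, $Q\le0.95$, $Q\ge-0.95$ on $[0,t_0]$, and $Q\le0$ on $[t_0,t_1]$;
\item[(A2)] $Q(t_1)=0$, $Q(t_2)=\frac12$, $\dot Q\ge\nu/(2M)$ on $[t_1,t_2]$, and $\dot Q\ge0$ on $[t_2,T]$;
\item[(A3)] $|\dot Q|\le C_0\nu/M$ and $\int_0^T|\dot Q|\,dt\le30MC_0$.
\end{itemize}
\end{Definition}

Given such an $S$, put $I(t)=\int_0^te^{\Gamma}$ and $\kappa^2=\pi\nu/(3KI(T))$. By (A1) and (A3) we have $\Lambda/(eP\nu)\le I(T)\le\Lambda$. Thus $\kappa^2=\Lambda^{-1+o(1)}$ as $P\to\infty$. Let $\psi_0$ be the symmetric function given in the first quadrant by
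\begin{equation}\label{seed}
\psi_0=\kappa\,e^{2\rho-q/2}\sum_{i=1}^3\sa_i\Big(-\frac{\rho}{KP},\frac qP\Big)w_i(\rho).
\end{equation}
Note that $e^{2\rho-q/2}=x_1^{1/2}x_2^{3/2}$.

Let $h(t,x)$ be measurable in $t$, and symmetric and harmonic in $x$, with
\begin{equation}\label{h}
|h|\le\Lambda^{-1}|x|^2\qquad\text{on }\mathcal A=\{-(3K+1)P<\log|x|<3P\}.
\end{equation}
Let $\chi$ be a Gevrey function of $\log|x|$ which equals $1$ on $[-(3K+\frac12)P,2P]$ and vanishes at distance $1$ from this interval, with bounds independent of $P$. Put $U'=\nabla^\perp(\chi h)$ and $U=S(t)(x_1,-x_2)+U'$. By the Cauchy estimates and formula \eqref{avg} below,
\begin{equation}\label{U}
|Z^\gamma v^{U'}|+|Z^\gamma\nabla U'|\le\Lambda^{-1}C^{|\gamma|+1}|\gamma|!^s .
\end{equation}
The band solves
\begin{equation}\label{band}
\partial_t\omega+(u+U)\cdot\nabla\omega=B\cdot\nabla j,\quad \partial_t\psi+(u+U)\cdot\nabla\psi=0,\quad(\omega,\psi)|_{t=0}=(0,\psi_0),
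\end{equation}
where $u=\nabla^\perp\Delta^{-1}\omega$, $B=\nabla^\perp\psi$ and $j=\Delta\psi$. The supports of $\omega$ and $\psi$ stay in the image of $\operatorname{supp}\psi_0$ under the flow, so only the values of $U$ on a compact set matter. The usual energy method gives a unique local solution, smooth in $x$, which continues as long as $\nabla u$ and $\nabla B$ are bounded.

\begin{Proposition}\label{P}
There are constants $K$, $P_0$, $c$ and $C$ such that for $P\ge P_0$ the solution of \eqref{band} exists on $[0,T]$ and has the following properties.
\begin{itemize}
\item[(i)] The functions $\omega$ and $\psi$ are supported in $\{-3KP<\rho<0,\ |q|\le2P\}$ and its reflections.
\item[(ii)] $\|\omega\|_2\le\Lambda^{-0.04}$ on $[0,t_0]$, $\|\omega\|_2\le C\nu$ on $[0,T]$, and $\|\omega\|_{L^\infty}\ge c\nu$ on $[t_1,T]$.
\item[(iii)] On $[0,t_1]$ we have $|\cS(0,t)|\le\Lambda^{-0.02}$ and $\|\nabla^2\psi\|_{C^1}\le\Lambda^{-0.02}e^{|\Gamma(t)|}$. When $Q(t)=-1$, we have $\|j(t)\|_{L^\infty}\ge\Lambda^{1/2}$.
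\item[(iv)] The function $S^+=-(S+\cS(0,\cdot))$ is $(P^+,M\nu)$-admissible on an interval $[0,T^+]\subset[0,T]$. Here $1.08P\le P^+\le1.12P$, $t_0^+=t_2$ and $t_2^+\ge t_2+1/\nu$.
\end{itemize}
\end{Proposition}

\begin{proof}
Put $\delta=10^{-4}$. We shall choose large constants $A$, $K$, $C_*$, $L$, $P_0$ in this order. Write $v=v^u$ and
\[
\sQ(\sigma,t)=Q(t)-\frac2P\int_0^t\cS(e^{-KP\sigma},t')\,dt'.
\]
For $\z^\pm=u\pm B$ let
\[
E_k=\max_\pm E_k(\z^\pm),\qquad V_l=\max_{\pm,\,|\gamma|=l}\|Z^\gamma v^{\z^\pm}\|_{L^\infty}.
\]
With an absolute constant $C_1$ fixed in Step 3, define $\tau(t)$ by $\dot\tau=-C_1(V_1+V_2+1)\tau$ and $\tau(0)=\Lambda^{-\delta}$. Put $k_1=\lceil\Lambda^3\rceil$ and
\[
e_k=\frac{\tau^k}{k!^s}E_k,\qquad G=\Lambda^{\delta L}\sum_{k=L}^{k_1}e_k .
\]
We use a continuity argument. Assume that up to some time $\bar t\le T$,
\begin{align}
&\|v\|_{C^{L+5}}\le\Lambda^{-0.02}&&\text{for }t\le t_1,\label{B1}\\
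&\|\omega\|_2\le A\nu/K,\quad\|\omega\|_{L+5}\le\Lambda^{8\delta},\quad-0.9\le\sQ\le1.3&&\text{for }t\ge t_1,\label{B2}\\
&G\le\Lambda^{C_*}.\label{B3}
\end{align}
We shall improve each bound. At $t=t_1$, Steps 1 and 4 show that \eqref{B2} holds with room to spare.

Let $Y_t$ be the flow of $V=v^{u+U}$ in the coordinates $y$, and let $(\rho_0,q_0)$ denote the initial position of a particle. Thus $\psi(t)=\psi_0\circ Y_t^{-1}$. Since $\partial_1^2=e^{-2\rho-q}Z_1(Z_1-1)$ and $\partial_2^2=e^{-2\rho+q}Z_2(Z_2-1)$, the force $\mathcal F=B\cdot\nabla j$ satisfies
\begin{equation}\label{F}
|Z^\gamma\mathcal F|\le C_\gamma e^{-4\rho+|q|}\max_{|\beta|\le|\gamma|+3}|Z^\beta\psi|^2 .
\end{equation}
The analogous bilinear bound holds for differences. Lemma \ref{BS} is applied with $N=4KP$. The supports lie in the required annulus by (i), which is verified in Steps 1 and 2.

\texttt{Step 1: The interval $[0,t_1]$.}
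By \eqref{B1} and \eqref{U}, $Y_t$ differs from the translation by $(\Gamma/2,-\Gamma/2)$ by $O(\Lambda^{-0.02})$ in $C^{L+5}$, and the same is true of the inverses. In particular $q=q_0+\Gamma+o(1)$, and (i) holds. Moreover, $\psi$ differs from the translate of $\psi_0$ by $O(\Lambda^{-0.02})\kappa e^{2\rho_0-q_0/2}$, together with $L+4$ derivatives.

Near the support we have $e^{-\Gamma-2q_0}\le1$ by (A1), and hence $e^{|q|-q_0}\le C(e^\Gamma+1)$. Integrating \eqref{lin} and using \eqref{F} for the error, we obtain
\begin{equation}\label{charge}
\omega(t)\circ Y_t=I(t)\{\psi_0,\partial_2^2\psi_0\}+O\big(\Lambda^{-0.02}\kappa^2I(t)+\kappa^2\big)\quad\text{in }C^{L+1}.
\end{equation}
Each derivative falling on $\sa_i$ gains a factor $1/P$. So Proposition \ref{p1} gives
\[
\{\psi_0,\partial_2^2\psi_0\}=\kappa^2\Big(\sum_i\sa_i^2W_i+O(1/P)\Big)\quad\text{in }C^{L+1}.
\]
Since $I(t_0)\le\Lambda^{0.95}$, it follows that
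\begin{equation}\label{low1}
\|\omega\|_L\le\Lambda^{-0.04}\ \text{on }[0,t_0],\qquad \|\omega\|_k\le C_k\nu/K\ \text{on }[0,t_1]\quad(k\le L),
\end{equation}
where $C_k$ does not depend on $K$ or $L$ once $P$ is large. As $I(T)-I(t_1)\le1$, we also get
\begin{equation}\label{charged}
\omega(t_1)\circ Y_{t_1}=\frac{\pi\nu}{3K}\Big(\sum_i\sa_i^2\Big(-\frac{\rho_0}{KP},\frac{q_0}P\Big)W_i(\rho_0)+O(1/P)\Big).
\end{equation}

On $[t_0,t_1]$ the support lies in $\{q\ge0.48P\}$. Thus \eqref{S} and \eqref{low1} give $|\cS(r,t)|\le\Lambda^{-0.02}$ for all $r$ and all $t\le t_1$. Next,
\[
\|\nabla^2\psi\|_{C^1}\le C\sup\kappa e^{|q|-q_0/2}\le C\kappa\Lambda^{0.475}e^{|\Gamma|}\le\Lambda^{-0.02}e^{|\Gamma|}.
\]
When $\Gamma=P$, at the image of a point where $\sa_1\neq0$ we have $j=\kappa e^{P+q_0/2}(\frac34\sa_1+o(1))$. This proves (iii).

\texttt{Step 2: The interval $[t_1,T]$.}
In this step the constants in $O(\cdot)$ may depend on $A$ and on the objects of Lemma \ref{model}, but not on $K$, $L$ or $P$. The interval has length at most $2M/\nu$. By Lemma \ref{BS}(b), along a trajectory
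\[
\dot\rho=O(\nu/K),\qquad \dot q=2S+2\cS(|x|)+O(\nu/K).
\]
Since $|S|+|\cS|=O(P\nu)$, a trajectory with $|q|\le2P$ at one time of the interval has $|q|=O(P)$ throughout. For such a trajectory, $\log|x|=\rho_0+O(P)$, and so $\cS(|x|)=\cS(e^{\rho_0})+O(P\nu/K)$. With $\sigma=-\rho_0/(KP)$ and $p=q_0/P$ we conclude that
\begin{equation}\label{traj}
\rho=\rho_0+O(1/K),\qquad q/P=p-\sQ(\sigma,t)+O(1/K).
\end{equation}
By \eqref{B2}, for large $K$ this proves (i). It also shows that on the support
\[
|q|-q_0\le P\max\{-\sQ,\ \sQ-2p\}+O(P/K)\le0.91P .
\]

By Lemma \ref{BS}(a) and \eqref{B2}, we have $\int\|\nabla_yV\|_{L^\infty}dt\le1$ for large $K$, and $\int\|\nabla_yV\|_{C^{L+4}}dt\le C_L\Lambda^{8\delta}$. The standard tame estimates for flows and compositions give
\begin{equation}\label{psi}
|Z^\gamma\psi|\le C_L\Lambda^{8\delta}\kappa e^{2\rho_0-q_0/2},\qquad|\gamma|\le L+4 .
\end{equation}
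Hence \eqref{F} yields $\|\mathcal F\|_L\le\Lambda^{-0.08}$. Now \eqref{tr}, Lemma \ref{BS}(a) and Gronwall's inequality give
\begin{equation}\label{low2}
\|\omega(t)\|_k\le C_k\big(\|\omega(t_1)\|_k+\Lambda^{-0.07}\big)e^{C_kAM/K},\qquad 1\le k\le L .
\end{equation}
Choosing $A$ large and then $K$ large, we get $\|\omega\|_2\le A\nu/(2K)$. Also $\|\omega\|_L\le C_L\nu$.

Along trajectories $\omega$ changes by at most $\Lambda^{-0.08}$. Together with \eqref{charged}, this completes the proof of (ii). Note that $\partial_\sigma\sQ=O(1)$, because $|r\partial_r\cS|\le C\|\omega\|_{L^\infty}$. By \eqref{charged} and \eqref{traj}, for $|q|\le2P$ and $\sigma=-\rho/(KP)$ we have
\[
\omega(t,\rho,q)=\frac{\pi\nu}{3K}\Big(\sum_i\sa_i^2\big(\sigma,\sQ(\sigma,t)+q/P\big)W_i(\rho)+O(1/K)\Big).
\]
Insert this in \eqref{S}. Three replacements each change the integral by $O(\nu)$: replacing the region $|x|>e^{-KP\sigma}$ by $\rho>-KP\sigma$, dropping $q/P$, and replacing $W_2$ by its mean. Since $\int\sech^2q\,dq=2$ and $|d\rho|=KP\,d\sigma$, we obtain
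\[
\cS(e^{-KP\sigma},t)=-\frac{P\nu}2\Big(\int_0^\sigma f\big(\sigma',\sQ(\sigma',t)\big)\,d\sigma'+O(1/K)\Big).
\]
So for large $K$, $\sQ$ satisfies \eqref{m1} in the variable $\theta=\nu(t-t_2)$. By (A2) and (A3), Lemma \ref{model} applies and gives $-0.85\le\sQ\le1.15$. We now fix $K$.

\texttt{Step 3: High derivatives.}
The bound \eqref{F} loses three derivatives, and $j$ is exponentially larger than $\omega$. We therefore need an estimate in which $\|\nabla B\|_{L^\infty}$ does not enter the growth rate. In this step $C$ does not depend on $L$ or $C_*$. Steps 1 and 2, Lemma \ref{BS} and Lemma \ref{Lie}(c) give
\begin{equation}\label{lows}
\begin{gathered}
\|v^B\|_{C^L}\le\Lambda^{-1/2},\qquad \|\nabla B\|_{C^L}\le\Lambda^2,\qquad \int\big(\|\nabla u\|_{L^\infty}+|S|\big)dt\le CP,\\
\int(V_1+V_2)\,dt\le C,\qquad V_l\le C_L\nu\ \ (1\le l\le L),\qquad E_k\le C_L\Lambda^C\ \ (k\le L).
\end{gathered}
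\end{equation}
In particular $\tau\approx\Lambda^{-\delta}$. For $C_*\ge C$, \eqref{B3} implies $E_k\le C_L\Lambda^{C_*}k!^s\tau^{-(k-L)_+}$ for all $k\le k_1$. By Lemma \ref{Lie}(c),
\begin{equation}\label{sup}
V_l+\max_{|\gamma|=l}\|Z^\gamma\omega\|_{L^\infty}\le C_L\Lambda^{C_*+C}(l+3)!^s\tau^{-(l+3-L)_+},\qquad l+3\le k_1 .
\end{equation}

In velocity form, \eqref{band} reads $\partial_t\z^\pm+\mathbb PF^\pm=0$, with
\[
F^\pm=(\z^\mp+U)\cdot\nabla\z^\pm+u_i\nabla U_i\mp B\cdot\nabla U .
\]
Write $\cL^\gamma F^\pm=(\z^\mp+U)\cdot\nabla\cL^\gamma\z^\pm+\mathcal R_\gamma$. The first term is orthogonal to $\cL^\gamma\z^\pm$ in $L^2$, and it has the same divergence as $\mathcal R'_\gamma=\cL^\gamma\z^\pm\cdot\nabla(\z^\mp+U)$. Let $R_k$ be the maximum of $\|\mathcal R_\gamma\|_{L^2}+\|\mathcal R'_\gamma\|_{L^2}$ over $|\gamma|=k$ and both signs. Lemma \ref{Lie}(b) gives
\begin{equation}\label{Ek}
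\dot E_k\le C\sum_{l=0}^kC^l\frac{k!}{(k-l)!}R_{k-l}.
\end{equation}

The terms in $F^\pm$ containing $S$ commute with $\cL^\gamma$. We estimate $\cL^\gamma\z^\pm\cdot\nabla B$ in two ways, directly and by Lemma \ref{Lie}(a). In the intermediate terms of Leibniz' rule we use Lemma \ref{Lie}(a), placing the factor of lower order in $L^\infty$. With \eqref{U}, this gives
\begin{align*}
R_k\le{}&C(\|\nabla u\|_{L^\infty}+|S|)E_k+C\min\big\{\Lambda^2E_k,\ \Lambda^{-1/2}(E_k+E_{k+1})\big\}\\
&+C\sum_{1\le l\le k/2}\binom kl(V_l+V_{l+1})(E_{k-l}+E_{k-l+1})\\
&+\Lambda^{-1}\sum_{l=0}^k\binom klC^{l+1}l!^s\big(E_{k-l}+\mathbf 1_{l\ge1}E_{k-l+1}\big).
\end{align*}
Multiply by $\tau^k/k!^s$ and sum over $L\le k\le k_1$. Put $\Sigma=\sum_{k=L}^{k_1}ke_k$. By \eqref{lows}, the terms containing some $E_m$ with $m<L$ contribute at most $C_L\Lambda^C\tau^L$. The others are treated as follows.

In the minimum we use the first bound if $k\ge\Lambda^2$, and the second otherwise. Since $\Lambda^{-1/2}\tau^{-1}(\Lambda^2+1)^{s-1}\le1$, the contribution is at most $C\Sigma$. No index larger than $k_1$ occurs.

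For the last line we use $\binom kl\ge k-l+1$ for $l\ge1$. The contribution is at most $\Sigma$.

For the middle line we use $\binom kl\ge k2^{l-1}/l$ for $1\le l\le k/2$. It implies
\[
\binom kl^{1-s}(k-l+1)^s\le2(k-l+1)(l2^{1-l})^{s-1}.
\]
So the contribution is at most
\[
C\Sigma\sum_{1\le l\le k_1/2}(l2^{1-l})^{s-1}\frac{\tau^{l-1}}{l!^s}(V_l+V_{l+1}).
\]
In this sum, the terms with $2\le l<L$ add up to at most $C_L\nu\tau$ by \eqref{lows}. Those with $l\ge L$ add up to at most $C_L\Lambda^{C_*+C}\tau^{L-5}$ by \eqref{sup}. If $\delta(L-5)>C_*+C$, the whole sum is at most $V_1+V_2+1$.

Finally, the sum over $l$ in \eqref{Ek} costs only a constant factor, because $C\tau\le\frac12$ and $R_m\le C_L\Lambda^C$ for $m<L$. Altogether,
\[
\dot G\le C(\|\nabla u\|_{L^\infty}+|S|)G+\Big(\frac{\dot\tau}\tau+C(V_1+V_2+1)\Big)\Lambda^{\delta L}\Sigma+C_L\Lambda^C .
\]
The constant in front of $V_1+V_2+1$ is absolute, and we take $C_1$ equal to it. Since the $\sa_i$ are Gevrey, $G(0)\le C_L\Lambda^C$. Gronwall's inequality and \eqref{lows} give $G\le C_L\Lambda^C$, with an exponent independent of $L$ and $C_*$. We fix $C_*$ larger than this exponent, and then $L$ as required above. This improves \eqref{B3} for large $P$.

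\texttt{Step 4: Conclusion.}
Suppose that $\|\omega\|_L\le H$ with $H\ge\Lambda^{-1}$. Interpolation with \eqref{sup} gives, for $n$ large and fixed,
\[
\|\omega\|_{L+5}\le C_{L,n}H^{1-5/n}\big(\Lambda^{C_*+C+\delta(n+4)}\big)^{5/n}\le H\Lambda^{6\delta}.
\]
Thus $\|\omega\|_{L+5}\le\Lambda^{7\delta}$ at all times, which completes the improvement of \eqref{B2}. On $[0,t_0]$, \eqref{low1} and Lemma \ref{BS}(c) give $\|v\|_{C^{L+5}}\le\Lambda^{-0.03}$. On $[t_0,t_1]$ the same bound follows from Lemma \ref{BS}(d) with $\epsilon=\Lambda^{-0.48}$. This improves \eqref{B1}. By \eqref{lows} the solution extends to $[0,T]$, and (i)--(iii) hold there.

It remains to prove (iv). By (i), $\cS(0,t)=\cS(e^{-3KP},t)$. Let $Q_c=\sQ(3,\cdot)$, $g=\max Q_c$ and $P^+=gP$. On $[0,t_1]$ we have $|Q_c-Q|+|\dot Q_c-\dot Q|\le\Lambda^{-0.02}$, and on $[t_1,T]$ Lemma \ref{model} applies. Hence $1.08\le g\le1.12$. The path associated with $(S^+,P^+)$ is $Q^+=-Q_c/g$.

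Let $t_0^+=t_2$. Let $t_1^+$ and $t_2^+$ be the unique times after $t_2+\theta_*/\nu$ at which $Q_c=0$ and $Q_c=-g/2$, and put $T^+=t_2^++\theta_e/(M\nu)$. By \eqref{m1} we have $|\dot Q_c-\dot Q|\le(C_0-1)\nu$ on $[t_1,T]$, so $|\dot Q_c|\le C_0\nu$. The path $Q_c$ therefore needs a time at least $0.02/(C_0\nu)$ to go from $-g/2$ to $-0.58$. Since $M\ge100C_0$, this gives $T^+\le T$ and $T^+-t_0^+\le2/\nu$.

Condition (A1) follows from $Q_c\ge-1.01$, from $Q_c\le0.96$ on $[0,t_2]$, and from $Q_c\ge0$ on $[t_2,t_1^+]$. Condition (A2) follows from $\dot Q^+\ge\nu/g$ after $t_1^+$. For (A3), the total variation of $Q^+$ is at most $(30+2)MC_0/1.08\le30MC_0$. Finally, $M\nu\le e^{\sqrt{P^+}}$ for large $P$.
\end{proof}

\section{Proof of Theorem \ref{MT}}

Each band is deformed by the larger ones and is very slightly perturbed by the smaller ones. We treat the first effect by induction and the second by a fixed point argument.

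The equations and the symmetry are preserved by the dilations $(u,B)\mapsto r(u,B)(x/r)$, which do not change the size of $\omega$, $j$ or $S$. They are also preserved by the reflection exchanging $x_1$ and $x_2$, which turns $S$ into $-S$.

Fix a large $P_1$ and put $\nu_m=2M^m$. Choose a $(P_1,\nu_1)$-admissible function $S_1$ with $t_0=0$ which vanishes for $t\ge t_s:=t_2+1/(2\nu_1)$. Such a function exists because $C_0\ge3$. The strain $S_1$ only serves to prepare the initial data, which will be the solution at time $t_s$.

\texttt{Step 1: Construction for a given feedback.}
Let $\mathcal X$ be the set of sequences $(\Omega_m)_{m\ge1}$ of symmetric functions on $(0,1)\times\{|x|<1\}$ with $\|\Omega_m(t)\|_{L^2}\le1$ for almost every $t$. With the product of the weak $L^2$ topologies, $\mathcal X$ is convex, compact and metrizable.

Given an element of $\mathcal X$, we define the bands inductively, starting from $r_1=1$. Suppose that $P_m$, $r_m$ and a $(P_m,\nu_m)$-admissible $S_m$ on $[0,T_m]$ are known, as well as the bands $n<m$, with velocity stream functions $\phi_n$. Put $\Lambda_m=e^{P_m}$, $\varrho_m=r_m\Lambda_m^{-(3K+2)}$ and
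\[
h_m=\sum_{n<m}\big(\phi_n-x_1x_2\,\partial_1\partial_2\phi_n(0)\big)+\Delta^{-1}\big[\Omega_m(t,\cdot/\varrho_m)\big].
\]
The $m$-th band $(\omega_m,\psi_m)$ is the solution given by Proposition \ref{P} for $S_m$ and $h_m$, in coordinates dilated by $r_m$ and, for even $m$, reflected. We denote its times by $t_{i,m}$. Part (iv) of the proposition provides $S_{m+1}$, $P_{m+1}$ and $T_{m+1}$. We set $r_{m+1}=r_m\Lambda_m^{-(3K+10)}$.

We must check \eqref{h}. By (i), the $m$-th band is supported in
\[
r_m\Lambda_m^{-3K}\le|x|\le2r_m\Lambda_m ,
\]
so different bands have disjoint supports. If $\omega_n$ vanishes for $|x|<R$, then by symmetry the $n$-th term of $h_m$ is harmonic there and at most $C\|\omega_n\|_{L^\infty}|x|^4/R^2$ for $|x|\le R/2$. On $r_m\mathcal A$ we have $|x|/R\le\Lambda_m^{-5}$ for every $n<m$. The last term of $h_m$ is harmonic for $|x|>\varrho_m$, and by symmetry it is at most $C\varrho_m^4/|x|^2\le C\Lambda_m^{-4}|x|^2$ on $r_m\mathcal A$. Since $\sum_{n<m}\nu_n\le\nu_m\le e^{\sqrt{P_m}}$, \eqref{h} follows.

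\texttt{Step 2: The fixed point.}
Define
\[
\tilde\Omega_m(t,x)=\sum_{n>m}\omega_n(t,\varrho_mx)\,\mathbf 1_{t\le T_n}.
\]
The $n$-th term is supported in $|x|\le\Lambda_{n-1}^{-6}$ and is bounded by $C\nu_n$. So the series converges in $L^2$, uniformly on $\mathcal X$, and $(\tilde\Omega_m)\in\mathcal X$.

The map $(\Omega_m)\mapsto(\tilde\Omega_m)$ is continuous. Indeed, take a convergent sequence in $\mathcal X$ and argue by induction on $m$. The numbers $P_m$, $r_m$, $T_m$ and the datum \eqref{seed} converge, because $P_m$ is the maximum of a uniformly convergent path and $t_{2,m}$ is a transversal crossing time. The external flows converge weakly in $t$, and they are uniformly smooth in $x$. The solutions of \eqref{band} are uniformly Lipschitz in time with values in $C^2$, by Steps 1 and 2 of Section 4. Hence every subsequence has a further subsequence converging to a solution of the limiting problem, and this solution is unique.

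By the Schauder--Tychonoff theorem there is a fixed point. We use the corresponding bands from now on. The times $T_m$ decrease, the times $t_{2,m}$ increase, and they have a common limit $T_\infty$. By (iv),
\begin{equation}\label{times}
1/\nu_m\le T_\infty-t_{2,m}\le2/\nu_m,\qquad t_{0,m+1}=t_{2,m}.
\end{equation}
In particular $t_s<T_\infty$.

Let $u_n=\nabla^\perp\phi_n$ and $t_s\le t<T_\infty$. On the support of the $m$-th band the cutoff $\chi$ equals $1$, and the external flow is exactly $\sum_{n\ne m}u_n$. The larger bands are accounted for by $S_m$ and the first part of $h_m$, and the smaller bands by $\Omega_m=\tilde\Omega_m$. Thus, with $u=\sum_nu_n$,
\begin{equation}\label{each}
\partial_t\omega_m+u\cdot\nabla\omega_m=\Dv(B_mj_m),\qquad\partial_t\psi_m+u\cdot\nabla\psi_m=0 .
\end{equation}

\texttt{Step 3: Regularity.}
Fix $T'<T_\infty$. For all large $m$ we have $t_{0,m}>T'$. For such $m$, (iii) gives $|\Gamma_{m+1}|\le|\Gamma_m|+2\Lambda_m^{-0.02}$ on $[0,T']$. So the $\Gamma_m$ are uniformly bounded there. By (ii) and (iii),
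\[
\|\omega_m\|_{C^1}+\|\nabla^2\psi_m\|_{C^1}\le C(T')\Lambda_m^{-0.02}\qquad\text{on }[0,T'].
\]
Since $P_{n+1}\ge1.08P_n$, we have $\sum_{n<m}P_n\le12.5P_m$. Hence $|x_1|,|x_2|\ge\Lambda_m^{-K'}$ on the $m$-th band, with $K'=41K+127$. For a function $f$ with this support, $\|f\|_{C^\alpha}\le C\Lambda_m^{K'\alpha}\|f\|_{C^1}$.

Take $\alpha=0.01/K'$. Then the series $\omega=\sum\omega_m$ and $\psi=\sum\psi_m$ converge in $C([0,T'];C^\alpha)$ and $C([0,T'];C^{2,\alpha})$, respectively. The sums have compact support, and they are smooth away from the origin. As $\omega$ has mean zero, $(u,B)\in C([0,T'];C^{1,\alpha}\cap L^2)$.

The supports are disjoint, so $Bj=\sum B_mj_m$. Summing \eqref{each}, we see that $(\omega,\psi)$ solves \eqref{e2} on $[t_s,T_\infty)$ in the sense of distributions. Hence $(u,B)$ is a classical solution of \eqref{e1} with $\mu=0$. It is unique, by the $L^2$ estimate for the difference of two Lipschitz solutions.

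\texttt{Step 4: Blow-up.}
Let $t\in[t_{2,m},t_{2,m+1}]$. By \eqref{times}, $T_\infty-t\approx1/\nu_m$. By (ii) we have $\|\omega_m(t)\|_{L^\infty}\ge c\nu_m$. The bands $n\le m+1$ have vorticity at most $C\nu_{m+1}$, and the bands $n\ge m+2$ have vorticity at most $1$. This proves \eqref{rate}, after translating time by $t_s$ and setting $T^*=T_\infty-t_s$.

Finally, by (iii) there is a time $t\in(t_{0,m},t_{1,m})$ with $\|j(t)\|_{L^\infty}\ge e^{P_m/2}$. At this time $(T_\infty-t)^{-1}\le\nu_m=2M^m$, while $P_m\ge1.08^{m-1}P_1$. The last assertion of the theorem follows for small $c$. \qed

\section{Appendix: Proofs of Lemmas \ref{BS} and \ref{Lie}}

For a symmetric field $a=\nabla^\perp\phi$, the component $a_i$ vanishes on $x_i=0$. Hence
\begin{equation}\label{avg}
v^a_1=-\int_0^1\partial_1\partial_2\phi(\theta x_1,x_2)\,d\theta,\qquad v^a_2=\int_0^1\partial_1\partial_2\phi(x_1,\theta x_2)\,d\theta .
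\end{equation}
These are averages of translates in $y$, so bounds for $\partial_1\partial_2\phi$ and its derivatives in $y$ pass to $v^a$. For a Fourier multiplier we have $[Z_i,m(D)]=-(\xi_i\partial_im)(D)$. Therefore
\begin{equation}\label{mult}
Z^\gamma\partial_1\partial_2\phi=\sum_{\beta\le\gamma}\binom\gamma\beta m_\beta(D)Z^{\gamma-\beta}\Delta\phi,\qquad m_\beta=(-\xi_1\partial_1)^{\beta_1}(-\xi_2\partial_2)^{\beta_2}\frac{\xi_1\xi_2}{|\xi|^2}.
\end{equation}
Each $m_\beta$ is even, homogeneous of degree zero, and vanishes on the axes. The function $m_0(e^{\lambda_1}\xi_1,e^{\lambda_2}\xi_2)$ is bounded and holomorphic for small complex $\lambda$, uniformly in $\xi$. So $|m_\beta|\le C^{|\beta|}|\beta|!$.

\begin{proof}[Proof of Lemma \ref{BS}]
Let $m$ be even, homogeneous of degree zero and smooth away from the origin. Let $f$ be symmetric and supported like $\omega$. We claim that
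\begin{equation}\label{cz}
\|m(D)f\|_{L^\infty}\le C_mN\|f\|_0,\qquad [m(D)f]\le C_m\|f\|_0,
\end{equation}
where $[\,\cdot\,]$ is the $C^{1/2}$ seminorm in $y$, taken over distances at most $1$.

By scaling and exchanging the variables, it is enough to work near a point $x$ with $|x|=1$ and $x_1\ge x_2>0$. Let $\chi$ be a smooth cutoff, supported in the disc of radius $\frac12$ about $x$ and equal to $1$ on the disc of radius $\frac14$. The kernel of $m(D)$ is homogeneous of degree $-2$. So near $x$ the function $m(D)((1-\chi)f)$ is bounded by $CN\|f\|_{L^\infty}$, and its gradient by $C\|f\|_{L^\infty}$.

On the support of $g=\chi f$ the first coordinate is at least $\frac15$. Thus $g$ is $C^{1/2}$ in $x_1$, uniformly in $x_2$. Write $m=m(0,1)+\tilde m$, and let $\Delta_k$ be the Littlewood--Paley blocks. Since $\tilde m$ vanishes on $\xi_1=0$, the kernel of $\Delta_k\tilde m(D)$ has zero integral in $x_1$ for each $x_2$. Hence
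\begin{equation}\label{lp}
\|\Delta_k\tilde m(D)g\|_{L^\infty}\le C2^{-k/2}\|f\|_0,\qquad k\ge0 .
\end{equation}
The low frequency part and its gradient are bounded by $C\|g\|_{L^1}$. So $\tilde m(D)g$ has norm at most $C\|f\|_0$ in $C^{1/2}(\R^2)$, in the variable $x$. The remaining term $m(0,1)g$ obeys \eqref{cz} trivially. This proves the claim.

Part (c) follows from \eqref{cz}, \eqref{mult} and \eqref{avg}. The same formulas give $[Z^\gamma\partial_1\partial_2\phi]\le C\|\omega\|_k$ for $|\gamma|\le k$. The gradient of a function is bounded by the sum of the seminorms of the function and of its gradient, and (a) follows.

For (b), take $|x|=1$. The part $\chi\omega$ contributes $O(\|\omega\|_0)$ to $\partial_1\partial_2\phi(x)$, and so does the rest of the disc $|x'|\le2$. For $|x'|\ge2$, the kernel at $x-x'$ differs from the kernel at $-x'$ by $O(|x'|^{-3})$. Thus $|\partial_1\partial_2\phi(x)+\cS(|x|)|\le C\|\omega\|_0$. Now use \eqref{avg}, noting that $|\cS(r')-\cS(r)|\le C\|\omega\|_{L^\infty}\log(1/\theta)$ for $\theta r\le r'\le r$.

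For (d) we may assume $\epsilon<\frac1{10}$. The far part is at most $CN\epsilon\|f\|_{L^\infty}$. If $x_2>x_1$, the near part vanishes. If $x_1\ge x_2$, then $g$ is supported in a strip of width $C\epsilon$. So the left side of \eqref{lp} is also at most $C2^k\epsilon\|f\|_{L^\infty}$, and the low frequency part is at most $C\epsilon\|f\|_{L^\infty}$. Since $m_\beta(0,1)=0$ and $\sum_{k\ge0}\min\{2^{-k/2},2^k\epsilon\}\le C\epsilon^{1/3}$, part (d) follows from \eqref{mult} and \eqref{avg}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lie}]
The first bound in (a) follows from $a\cdot\nabla b=\sum_iv^a_iZ_ib$. For the second, write
\[
(a\cdot\nabla b)_l=\sum_i\frac{x_la_i}{x_i}(Z_i+\delta_{il})v^b_l .
\]
If $i\ne l$, Hardy's inequality in $x_i$ and $\Dv a=0$ give
\[
\|x_la_i/x_i\|_{L^2}\le2\|x_l\partial_ia_i\|_{L^2}=2\|Z_la_l\|_{L^2}.
\]

For (b), note that $\cL_1$ and $\cL_2$ generate the pull-back by the dilations $x_i\mapsto e^{\lambda_i}x_i$. Conjugating $I-\mathbb P$ by this pull-back gives the multiplier
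\[
\frac{(H\xi)\otimes\xi}{H\xi\cdot\xi},\qquad H=\operatorname{diag}(e^{-2\lambda_1},e^{-2\lambda_2}).
\]
It annihilates divergence free fields, and it is bounded and holomorphic for small complex $\lambda$. The operators $-\mathbb P_\beta$, $\beta\ne0$, are its derivatives at $\lambda=0$, and the Cauchy estimates apply.

For (c), $\cL^\gamma a$ is a sum of multipliers of order $-1$ applied to functions $Z^\beta\zeta$ with $\beta\le\gamma$. These functions have mean zero and are supported in $|x|\le2\lambda$, which gives the bound for $E_k(a)$. Next,
\[
\zeta=e^{-q}Z_1v^a_2-e^qZ_2v^a_1,\qquad Z^\beta v^a_i=(\cL^\beta a)_i/x_i .
\]
Leibniz' rule and the assumption on the support give, for $|\gamma|=n$,
\[
\|Z^\gamma\zeta\|_{H^2}\le C\lambda^C\sum_{m\le n}\binom nm\max_{i\le3}E_{m+i}(a).
\]
We conclude by \eqref{avg}, \eqref{mult} and the inequality $\|m(D)f\|_{L^\infty}\le C\|m\|_{L^\infty}\|f\|_{H^2}$.
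\end{proof}

\end{document}
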